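\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[authoryear]{natbib}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{assA}{Assumption A}
\newtheorem*{assB}{Assumption B}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Optimal Error of Heteroscedastic Mean Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every sequence $\sigma_1,\ldots,\sigma_n$, how accurately $\mu$ can be estimated from independent observations $X_i\sim\mathcal N(\mu,\sigma_i^2)$ with unknown variances. The answer is an explicit multiscale function of the $\sigma_i$. One estimator, free of tuning parameters, attains it, and its guarantee extends to all symmetric unimodal distributions. A matching lower bound holds at constant confidence even if the variances are known up to a permutation. The two bounds differ only by a constant factor in the error and a constant factor in the sample size. As a consequence, if $k\ge C\log n$ of the variances are at most one, the minimax error is of exact order
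\[
\frac{\sqrt n}{k^2}\log\frac{e\sqrt n}{k^2}\quad\text{for }k\le n^{1/4},
\qquad\quad
\Big(\frac{n}{k^4}\Big)^{1/6}\quad\text{for }k\ge n^{1/4}.
\]
\end{abstract}

\section{Introduction}

Suppose that independent measurements $X_1,\ldots,X_n$ of a number $\mu$ have different and unknown precisions. To describe the results, let $X_i\sim\mathcal N(\mu,\sigma_i^2)$. \citet*{DLLZ} combined the sample median with the modal interval estimator, and showed that the error of the combination is bounded by the better of their bounds for the two. They asked for lower bounds that hold for general $\sigma_1,\ldots,\sigma_n$. Their upper bound has since been improved by polynomial factors. The best bounds available still lose several powers of $\log n$, and the benchmark with which they are compared is known to be a lower bound only when the variances are drawn at random.

In this note we find the optimal error. It depends on two functions of a scale $w>0$,
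\begin{equation}\label{eq:gauss}
m(w)\asymp\sum_{i=1}^n\Big(1\wedge\frac{w}{\sigma_i}\Big)^3,
\qquad
N(w)\asymp\sum_{i=1}^n\Big(1\wedge\frac{w}{\sigma_i}\Big).
\end{equation}
The first is a smoothed count of the observations with $\sigma_i\le w$. The second is the expected number of observations within distance $w$ of $\mu$. Thus $m(w)^2/N(w)$ is a squared signal-to-noise ratio for the peak of width $w$ at $\mu$. Adding these ratios over all widths above $r$ gives
\begin{equation}\label{eq:Gamma}
\Gamma(r,s)=\int_r^\infty\frac{m(w)^2}{N(w)}\Big(1\wedge\frac{s^2}{w^2}\Big)\frac{dw}{w},
\end{equation}
which measures the information about a shift of size $s$. A peak of width $r$ has about $s/r$ possible positions in an interval of length $s$, and the information must pay for this search. Accordingly, we call $s$ admissible if, for some $r$,
\[
m(r)\ge\kappa\log\frac1\delta
\quad\text{and}\quad
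\Gamma(r,s)\ge\kappa\Big(\log\frac1\delta+\log_+\frac sr\Big),
\]
and we let $s^*$ be the supremum of the scales that are not admissible.

Theorem \ref{thm:upper} gives an estimator whose error is at most $8s^*$ with probability $1-\delta$, when $\kappa$ is a large numerical constant. Theorem \ref{thm:lower} shows that, when $\kappa$ is a small constant, an error of order $s^*$ cannot be avoided. This holds for every fixed sequence of variances at constant confidence, and for every $\delta\in[e^{-n},e^{-2}]$ if the variances are drawn independently from a known distribution. Changing $\kappa$ has the same effect as replicating the sample. Hence, given a constant number of observations for each $\sigma_i$, our estimator is as accurate, up to a constant, as any estimator that has one observation for each $\sigma_i$ and knows the variances up to a permutation.

Section \ref{sec:adm} collects the basic properties of admissible scales. Section \ref{sec:tests} constructs a test that decides on which side of a given point $\mu$ lies, and Section \ref{sec:est} turns it into an estimator. The lower bound is proved in Section \ref{sec:lower}. Section \ref{sec:ex} contains examples and comparisons.

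\subsubsection*{Related work}

The problem was studied by \citet{CDKL}, \citet{PJL} and \citet{DLLZ}. \citet{LY} introduced the subset-of-signals model, in which $k$ of the variances are at most one. They proved lower bounds of order $(n/k^4)^{1/2}$ and $(n/k^4)^{1/6}$ on the two sides of $k=n^{1/4}$. \citet{CV24} matched these up to polylogarithmic factors. Corollary \ref{cor:sos} closes the remaining gap, and shows that the first lower bound misses a logarithm. For higher dimensions and for regression, see \citet{DKLP} and \citet{CS}.

The strongest general bounds use the Hellinger modulus $\omega$ of the average distribution, defined in Section \ref{sec:ex}. For i.i.d.\ samples from a mixture of $K$ symmetric log-concave densities, \citet{CV25} obtain the error $\omega(CK\log(n/\delta)\log^2(n)/n)$. Closest to our work, \citet*{HSS} show for normal observations that a profile likelihood estimator has error $C\omega(C\lambda/n)$, where
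\[
\lambda=\log^6\Big(\frac{n\sigma_{\max}}{\sigma_{\min}}\Big)\log\log\Big(\frac{n\sigma_{\max}}{\sigma_{\min}}\Big)+\log\frac1\delta .
\]
They point out that Le Cam's lower bound $\omega(1/n)$ does not apply to a fixed sequence of variances, and conjecture that it remains the right benchmark there. Corollary \ref{cor:hell} replaces $\lambda$ by $\log(n/\delta)$ and proves the lower bound $c\,\omega(c/n)$ for fixed sequences. The remaining $\log n$ cannot be removed, so $\omega$ does not describe the optimal error to the precision sought here. This contrasts with i.i.d.\ samples from a symmetric density with monotone hazard rate, for which \citet{WG} attain $\omega(C\log(1/\delta)/n)$ adaptively. Their class does not contain general normal scale mixtures.

Several ingredients come from earlier work. Comparing the counts on the two sides of a candidate point, at many widths, is the idea of \citet{CV24}. Estimated score functions go back to \citet{Stone} and others, and \citet{WG} combine dyadic scales with data-driven weights. Penalties that depend on the scale are standard in multiscale testing \citep{DS,DW}. Khinchine's representation is used for heteroscedastic noise by \citet{CS}. Our lower bound relies on the second moment method for mixtures \citep{IS}.

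\subsubsection*{Notation}

We write $a\wedge b$ and $a\vee b$ for the minimum and maximum, $a_\pm=(\pm a)\vee0$, $\log_+a=(\log a)_+$, and $0/0=0$. The letters $c,C$ stand for positive numerical constants that may differ between occurrences. Under Assumption B they may depend on its parameter $\beta$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide such constants. The number of observations in a set $I$ is $D(I)$. We put $H^2(p,q)=\int(\sqrt p-\sqrt q)^2$, and use the standard inequalities $\mathrm{TV}^2\le H^2\le\mathrm{KL}\le\log(1+\chi^2)$. Throughout, $n\ge2$ and $L=\log(1/\delta)\ge1$.

\section{Admissible scales}\label{sec:adm}

The upper bound requires neither moments nor a common shape.

\begin{assA}
The variables $X_1,\ldots,X_n$ are independent, and $X_i$ has density $f_i(x-\mu)$, where $f_i$ is even and non-increasing on $(0,\infty)$.
\end{assA}

By Khinchine's theorem \citep[Section V.9]{Feller}, we may write $X_i=\mu+W_iU_i$, where $W_i>0$, the $U_i$ are uniform on $[-1,1]$, and all these variables are independent. We use the version $f_i(x)=\E[\IND_{W_i>|x|}/(2W_i)]$. Set $f=\sum_if_i$, $m_i(w)=\PP\{W_i\le w\}$, and
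\[
m(w)=\sum_{i=1}^nm_i(w),\qquad
N(w)=\sum_{i=1}^n\PP\{|X_i-\mu|\le w\}=m(w)+2wf(w).
\]
For normal observations $W_i/\sigma_i$ has the $\chi_3$ distribution, which gives \eqref{eq:gauss}. Define $\Gamma$ by \eqref{eq:Gamma}, and let
\[
h(w)=\frac{m(w)^2}{N(w)},\qquad F(w)=\frac{N(w)}{w}=\int\frac{dm(u)}{u\vee w}.
\]
Then $h\le m\le N\le n$. The function $F$ is non-increasing and locally Lipschitz, with $F'(w)=-m(w)/w^2$ almost everywhere. It follows that, for $v\le w$,
\begin{equation}\label{eq:basic}
h(v)\le\frac wvh(w),\qquad h(w)\le3\Gamma(w,w),\qquad
\log\frac{F(v)}{F(w)}=\int_v^w\frac{m(u)}{N(u)}\frac{du}{u}.
\end{equation}

\begin{definition}
Fix $\kappa>0$ and $L\ge1$. A scale $s>0$ is \underline{admissible} if there is an $r>0$, called a witness, such that
\[
m(r)\ge\kappa L\quad\text{and}\quad\Gamma(r,s)\ge\kappa\big(L+\log_+(s/r)\big).
\]
We set $s^*(\kappa,L)=\sup\{s>0: s\text{ is not admissible}\}\in(0,\infty]$.
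\end{definition}

\begin{remark}\label{rem:rep}
If each $f_i$ is used for $K$ independent observations, then $m$, $N$ and $\Gamma$ are multiplied by $K$, so $s^*(\kappa,L)$ becomes $s^*(\kappa/K,L)$. Likewise, replacing $m$ and $N$ by the sums in \eqref{eq:gauss} only affects $\kappa$ by a constant factor.
\end{remark}

The following conditions are convenient in examples.

\begin{lemma}\label{lem:crit}
The scale $s$ is admissible in each of these cases:
\begin{itemize}
\item[(a)] $N(s)^2\ge32\kappa nL$;
\item[(b)] $\kappa\ge1$, and $m(r)\ge4\kappa L$ and $\Gamma(r,s)\ge\kappa(L+2\log n)$ for some $r$;
\item[(c)] $\kappa\ge1$, and $F(s)\le F(t)/4$ and $N(t)\ge8\kappa(L+2\log n)$ for some $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (b) is immediate if $s\le n^2r$. Otherwise \eqref{eq:basic}, $N(r)\ge1$ and $N(s)\le n$ give
\[
\Gamma(r,s)\ge m(r)\log\frac{F(r)}{F(s)}\ge4\kappa L\log\frac{s}{nr}\ge2\kappa L\log\frac sr\ge\kappa\Big(L+\log\frac sr\Big).
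\]
For the other parts, given $t$, let $r<r'$ be the first points at which $F$ equals $F(t)/2$ and $F(t)/4$. Then $r>t$ and $r'\le4n/F(t)$. Also $m(r)\ge N(t)/2$, because $F(t)/2=\int_t^rm(w)w^{-2}dw\le m(r)/t$. The integrand of $\Gamma(r,s)$ equals $(w\wedge s)^2F'(w)^2/F(w)$, so by the Cauchy--Schwarz inequality
\[
\Big(\frac{F(t)}4\Big)^2\le\Gamma(r,s)\,\frac{F(t)}2\int_r^{r'}\frac{dw}{(w\wedge s)^2}.
\]
In (a) take $t=s$. The integral is at most $r'/s^2$, so $\Gamma(r,s)\ge N(s)^2/(32n)$. Since also $m(r)\ge N(s)^2/(2n)$, the point $r$ is a witness. In (c) we have $r'\le s$, so the integral is at most $1/t$. Thus $\Gamma(r,s)\ge N(t)/8$, and (b) applies.
\end{proof}

The information grows as we move above $s^*$. This will let us take a union bound over all scales at no cost.

\begin{lemma}\label{lem:chain}
If $s\ge t>s^*(\kappa,L)$, then there is an $r$ with $m(r)\ge\kappa L$ and
\[
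\Gamma(r,s)\ge\frac\kappa9\Big(L+\log_+\frac sr+\log\frac st\Big).
\]
\end{lemma}

\begin{proof}
Let $s_0=s$. While $s_k\ge t$, choose a witness $r_k$ for $s_k$ and put $s_{k+1}=(r_k\wedge s_k)/2$. Let $K$ be the last index with $s_K\ge t$, and let $r=\min_{k\le K}r_k$. A point $w$ satisfies $r_k\le w\le s_k$ for at most one $k$, and $\sum_{k:s_k<w}s_k^2/w^2\le\frac43(1\wedge s^2/w^2)$. Therefore
\[
3\Gamma(r,s)\ge\sum_{k\le K}\Gamma(r_k,s_k)\ge\kappa\sum_{k\le K}\Big(L+\log_+\frac{s_k}{r_k}\Big).
\]
The $k$-th term of the last sum is at least $\log(s_k/s_{k+1})$. Since $s_{K+1}\le r\wedge t$, the sum is at least each of $L$, $\log_+(s/r)$ and $\log(s/t)$.
\end{proof}

\section{Testing on which side the mean lies}\label{sec:tests}

Fix a point $z$ and a scale $s$. We construct two statistics that are small when $\mu\le z$. When $z+s\le\mu\le z+5s$, one of them collects the information from widths below $s$, and the other from widths above $s$.

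We use the following form of Hoeffding's inequality. If $\varepsilon_i\in\{-1,1\}$ are independent with $\E\varepsilon_i\le0$, and $a_i\ge0$, then $Y=(\sum a_i\varepsilon_i)_+^2/\sum a_i^2$ satisfies
\begin{equation}\label{eq:hoef}
\PP\{Y>u\}\le e^{-u/2},\qquad\E e^{Y/4}\le2 .
\end{equation}
Let $\wh m(w)$ be the smaller of $\#\{i:W_i\le w,\ X_i\le\mu\}$ and $\#\{i:W_i\le w,\ X_i\ge\mu\}$, and consider the event
\[
\mathcal E_r=\big\{\wh m(w)\ge m(w)/8\ \text{ and }\ D([\mu-w,\mu+w])\le4N(w)\ \text{ for all }w\ge r\big\}.
\]
By Lemma \ref{lem:count}(a) in the Appendix, $\PP(\mathcal E_r)\ge1-Ce^{-cm(r)}$.

\subsubsection*{Small widths}

If $\mu\le z$, all densities are non-increasing to the right of $z$. We look for a chain of nested intervals that contradicts this. For $d\ge0$ let $G_d=[z+s,z+5s]\cap(z+2^{-d-1}s\Z)$. For $x\in G_d$ let $I_j=(x-2^{-j}s,x]$, and define
\[
T(x,d)=\sum_{j=1}^d\frac{\big(2D(I_j)-D(I_{j-1})\big)_+^2}{D(I_{j-1})},
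\qquad
T=\sup_{d\ge0}\max_{x\in G_d}\big(T(x,d)-9d\big)\ge0 .
\]

\begin{proposition}\label{prop:small}
Let Assumption A hold. If $\mu\le z$, then $\PP\{T>u\}\le18e^{-u/4}$. If $z+s\le\mu\le z+5s$ and $r\le s/4$, then
\[
\PP\Big(\mathcal E_r\cap\Big\{T<2^{-11}\int_r^{s/4}h(w)\frac{dw}w-18\log\frac sr-u\Big\}\Big)\le e^{-u/4}.
\]
\end{proposition}

\begin{proof}
Fix $x$. Let $\mathcal F_j$ be generated by all the $W_i$ and the indicators $\IND_{X_i\in I_l}$, $l\le j$. Given $\mathcal F_{j-1}$, the variable $Z_j=2D(I_j)-D(I_{j-1})$ is a sum of $D(I_{j-1})$ independent signs, one for each observation in $I_{j-1}$. A sign is $+1$ if the observation falls in the right half $I_j$. The signs have non-positive means if $\mu$ is to the left of the midpoint of $I_{j-1}$, and non-negative means if it is to the right.

If $\mu\le z$, applying \eqref{eq:hoef} successively gives $\E e^{T(x,d)/4}\le2^d$. As $|G_d|\le9\cdot2^d$, we get $\E e^{T/4}\le9\sum_{d\ge0}(4e^{-9/4})^d\le18$, which proves the first claim.

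For the second, put $v_j=2^{-j-1}s$, and let $d\ge1$ be the largest integer with $v_d\ge r$. Choose $x\in G_d$ with $\mu\le x<\mu+v_d$. For $1\le j\le d$,
\[
[\mu-v_j,\mu]\subset I_j\subset I_{j-1}\subset[\mu-4v_j,\mu+4v_j].
\]
The observations in $I_{j-1}$ with $W_i\le v_j$ all lie in $I_j$, and there are at least $\wh m(v_j)$ of them. Let $\xi_j$ be the sum of the remaining signs. Then $\wh m(v_j)\le(Z_j)_++(\xi_j)_-$. By \eqref{eq:hoef}, the sum $\Xi=\sum_{j=1}^d(\xi_j)_-^2/D(I_{j-1})$ satisfies $\E e^{\Xi/4}\le2^d$, so $\PP\{\Xi>3d+u\}\le e^{-u/4}$. On $\mathcal E_r$ we have $D(I_{j-1})\le16N(v_j)$, and hence
\[
T(x,d)+\Xi\ge\frac12\sum_{j=1}^d\frac{\wh m(v_j)^2}{D(I_{j-1})}\ge2^{-11}\sum_{j=1}^dh(v_j)\ge2^{-11}\int_r^{s/4}h(w)\frac{dw}{w}.
\]
The last step uses \eqref{eq:basic} on each interval $[v_j/2,v_j]$. Finally, $12d\le18\log(s/r)$.
\end{proof}

\subsubsection*{Large widths}

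Here we use a weighted sign statistic. Its weights depend only on the distances $|X_i-z|$, so estimating them does not affect the bound for $\mu\le z$. For $j\ge4$ let $w_j=2^js$, $D_j=D([z-w_j,z+w_j])$ and $Y_j=2D_j-D_{j+1}$. Define
\[
\wh a_j=2^{-j}\frac{(Y_j)_+}{D_{j+1}},\qquad
\psi_i=\max\{\wh a_j:j\ge4,\ |X_i-z|\le w_j\},
\]
\[
S=\frac{\big(\sum_i\psi_i\,\mathrm{sgn}(X_i-z)\big)_+^2}{\sum_i\psi_i^2}.
\]

\begin{proposition}\label{prop:large}
Let Assumption A hold. If $\mu\le z$, then $\PP\{S>u\}\le e^{-u/2}$. If $z+s\le\mu\le z+5s$, then
\[
\PP\{S<c\,\Gamma(s/4,s)\}\le Ce^{-c\,\Gamma(s/4,s)}.
\]
\end{proposition}

\begin{proof}
If $\mu\le z$, then given the distances $|X_i-z|$ the signs are independent with non-positive means, and \eqref{eq:hoef} applies.

Now let $z+s\le\mu\le z+5s$. In this proof $m_j,N_j,h_j$ denote the values of $m,N,h$ at $w_j/2$. Put $\gamma=\sum_{j\ge4}4^{-j}h_j$. By \eqref{eq:basic}, $\Gamma(s/4,s)\le C\gamma$. It is therefore enough to show that $\PP\{S<c\gamma\}\le Ce^{-c\gamma}$, and we may assume $\gamma\ge1$.

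\emph{The weights.} Condition on $W_i$ and consider the contribution of $X_i$ to $Y_j$, recalling that $|\mu-z|\le w_j/2$. If $W_i\le w_j/2$, the contribution is $1$. Otherwise $|X_i-z|$ has a non-increasing density, so the contribution has non-negative mean. The mean is zero if $W_i>4w_j$. Thus
\[
m_j\le\E Y_j\le m_{j+3},\qquad N_j\le\E D_{j+1}\le N_{j+3}\le8N_j ,
\]
and both $Y_j$ and $D_{j+1}$ have variance at most $8N_j$. Let $e_j=\frac14(\sqrt{2^j\gamma N_j}+2^j\gamma)$. By Bernstein's inequality, outside an event of probability $\sum_j4e^{-c2^j\gamma}\le Ce^{-c\gamma}$, both variables are within $e_j$ of their means for every $j\ge4$. This has two consequences.

First, if $N_j\ge2^j\gamma$, then $D_{j+1}\ge N_j/2$ and $(Y_j)_+^2/D_{j+1}\le32h_{j+3}+2^j\gamma$. If $N_j<2^j\gamma$, then $(Y_j)_+^2/D_{j+1}\le D_{j+1}\le9\cdot2^j\gamma$. Hence
\begin{equation}\label{eq:var}
\sum_i\psi_i^2\le\sum_{j\ge4}\wh a_j^2D_j\le\sum_{j\ge4}4^{-j}\big(32h_{j+3}+9\cdot2^j\gamma\big)\le C\gamma .
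\end{equation}
Second, let $\mathcal J=\{j\ge4:h_j\ge2^j\gamma\}$, and note that $\sum_{j\in\mathcal J}4^{-j}h_j\ge\gamma/2$. For $j\in\mathcal J$ we have $e_j\le m_j/2$, so $\wh a_j\ge a_j:=2^{-j}m_j/(18N_j)$. Therefore
\[
\psi_i\ge\psi_i^0:=\max\{a_j:j\in\mathcal J,\ W_i\le w_j/2\},
\]
where the maximum of the empty set is zero.

\emph{The signs.} Call $i$ decisive if $2z-X_i\notin[\mu-W_i,\mu+W_i]$. This property is determined by $(W_i,|X_i-z|)$. Given all these pairs, the decisive indices have sign $+1$, and the other signs are independent and symmetric. Given $W_i$, the index $i$ is decisive with probability
\[
1\wedge\frac{\mu-z}{W_i}\ge\sum_{j\ge4}2^{-j}\IND_{W_i\le w_j/2}.
\]
So $\sum_{i\text{ decisive}}\psi_i^0$ is a sum of independent $[0,1]$-valued variables with mean at least $\sum_{j\in\mathcal J}2^{-j}a_jm_j\ge\gamma/36$. By Chernoff's bound, it is at least $\gamma/72$ except with probability $e^{-c\gamma}$. By \eqref{eq:hoef}, the other indices contribute at least $-(\eta\gamma\sum_i\psi_i^2)^{1/2}$ to $\sum_i\psi_i\,\mathrm{sgn}(X_i-z)$, except with probability $e^{-\eta\gamma/2}$. Together with \eqref{eq:var}, this gives $\sqrt S\ge c\sqrt\gamma-\sqrt{\eta\gamma}$. Taking $\eta$ to be a small constant completes the proof.
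\end{proof}

\section{An adaptive estimator: bisection on a dyadic grid}\label{sec:est}

Let $E_+=T+S$, and let $E_-$ be the same statistic computed from the reflected sample $2z-X_1,\ldots,2z-X_n$. The \emph{test at $(z,s)$} answers RIGHT if $E_+>E_-$, and LEFT otherwise.

\begin{proposition}\label{prop:test}
There is a numerical constant $C_1$ such that, under Assumption A, if $s\le|\mu-z|\le5s$ and $\Gamma(r,s)\ge C_1\log_+(s/r)$, then
\[
\PP\big(\mathcal E_r\cap\{\text{the test at $(z,s)$ gives the wrong side}\}\big)\le Ce^{-c\Gamma(r,s)}.
\]
\end{proposition}

\begin{proof}
By symmetry assume $\mu>z$, and write $\Gamma=\Gamma(r,s)$. Either $\Gamma(s/4,s)\ge\Gamma/2$, or $r<s/4$ and $\int_r^{s/4}h(w)\,dw/w\ge\Gamma/2$. Apply Proposition \ref{prop:large} in the first case, and Proposition \ref{prop:small} with $u=2^{-14}\Gamma$ in the second. For $C_1$ large we obtain $\PP(\mathcal E_r\cap\{E_+<c\Gamma\})\le Ce^{-c\Gamma}$. The reflected sample has its center to the left of $z$, so $\PP\{E_->u\}\le19e^{-u/8}$. Take $u=c\Gamma/2$.
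\end{proof}

\begin{framed}
\begin{itemize}
\item Let $s$ be the smallest integer power of $2$ with $s\ge\max_iX_i-\min_iX_i$. Let $y$ be the largest multiple of $2s$ with $y\le\min_iX_i$.
\item Repeat the following step. If the test at $(y+s,s)$ answers RIGHT, replace $y$ by $y+2s$. Otherwise, if the test at $(y-s,s)$ answers LEFT, replace $y$ by $y-2s$. In every case, then replace $s$ by $s/2$.
\item Return the common point $\wh\mu$ of the nested intervals $[y-4s,y+4s]$.
\end{itemize}
\end{framed}

The estimator is a symmetric function of the sample and does not depend on the confidence level.

\begin{theorem}\label{thm:upper}
There is a numerical constant $\kappa_1\ge1$ such that, under Assumption A, for every $L\ge1$, with probability at least $1-e^{-L}$,
\[
|\wh\mu-\mu|\le8\,s^*(\kappa_1,L).
\]
\end{theorem}

\begin{proof}
We may assume that $s^*=s^*(\kappa_1,L)$ is finite, which implies $n\ge\kappa_1L$. Fix $t>s^*$, and let $r_0=\min\{r:m(r)\ge\kappa_1L\}$. Consider the pairs $(z,s)$ such that $s\ge t$ is a power of $2$, $z\in s\Z$ and $s\le|\mu-z|\le5s$. This family is deterministic and has at most ten members for each $s$. Apply Proposition \ref{prop:test} to each of them, with the $r\ge r_0$ given by Lemma \ref{lem:chain}, and note that $\mathcal E_{r_0}\subset\mathcal E_r$. The probability that one of these tests is wrong, or that $\mu\notin[\min_iX_i,\max_iX_i]$, is at most
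\[
2^{1-n}+Ce^{-c\kappa_1L}+C\sum_{s\in2^{\Z},\,s\ge t}e^{-c\kappa_1L}(t/s)^{c\kappa_1}\le e^{-L}
\]
if $\kappa_1$ is large enough.

Outside this event the initial interval contains $\mu$. Suppose that $\mu\in[y-4s,y+4s]$ and $s\ge t$. Since $y\in2s\Z$ at all times, the tests at $y\pm s$ are correct whenever $\mu$ is at distance at least $s$ from the tested point. So a move to the right implies $\mu>y$, a move to the left implies $\mu<y$, and no move implies $|\mu-y|<2s$. In each case the next interval contains $\mu$. The first interval with $s<t$ therefore contains both $\mu$ and $\wh\mu$, and $|\wh\mu-\mu|\le8t$. Let $t$ decrease to $s^*$.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

A density with jumps, such as the uniform, carries information that $\Gamma$ does not count. The lower bound therefore needs some smoothness.

\begin{assB}
Each $f_i$ is locally absolutely continuous on $(0,\infty)$, and for some $\beta>0$, all $i$ and almost all $x>0$,
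\[
x^2|f_i'(x)|\le\beta m_i(x),\qquad x^3f_i'(x)^2\le\beta m_i(x)f_i(x).
\]
\end{assB}

The normal, Laplace and Student densities satisfy this assumption. It is invariant under scaling and, by the Cauchy--Schwarz inequality, under taking mixtures. In particular, one numerical $\beta$ serves for all normal scale mixtures.

\begin{theorem}\label{thm:lower}
Let Assumptions A and B hold. There are $\kappa_0,c_0>0$, depending only on $\beta$, such that the following holds for every estimator $\wt\mu$, even one that depends on $f_1,\ldots,f_n$.
\begin{itemize}
\item[(i)] There are a value of $\mu$ and a permutation $\pi$ such that
\[
\PP\big\{|\wt\mu(X_{\pi(1)},\ldots,X_{\pi(n)})-\mu|\ge c_0s^*(\kappa_0,1)\big\}\ge2/5>e^{-1}.
\]
\item[(ii)] If $f_1=\cdots=f_n$ and $2\le L\le n$, there is a value of $\mu$ such that
\[
\PP\{|\wt\mu-\mu|\ge c_0s^*(\kappa_0,L)\}>e^{-L}.
\]
\end{itemize}
\end{theorem}

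The idea is to extract uniformly distributed points from the imprecise observations, and to hide the informative observations among them. The first lemma measures how well they are hidden.

\begin{lemma}\label{lem:hide}
Let $g_1,\ldots,g_a$ be probability densities on a set $A$ of Lebesgue measure $|A|<\infty$. Draw independently one point from each $g_i$ and $B$ uniform points from $A$, and list them in random order. Let $\Lambda$ be the density of the list with respect to the uniform law $Q$ on $A^{a+B}$. Define $\Lambda'$ in the same way from other densities $g_1',\ldots,g_a'$. Then
\[
\E_Q\Lambda\Lambda'\le\prod_{i=1}^a\Big(1+\frac{|A|}{B+1}\sum_{l=1}^a\int g_ig_l'\Big).
\]
\end{lemma}

\begin{proof}
We have $\Lambda(x)=\E_\pi\prod_i|A|g_i(x_{\pi(i)})$, where $\pi$ is a uniform injection of $\{1,\ldots,a\}$ into $\{1,\ldots,a+B\}$. With an independent copy $\pi'$,
\[
\E_Q\Lambda\Lambda'=\E_{\pi,\pi'}\prod_{(i,l):\,\pi(i)=\pi'(l)}|A|\int g_ig_l'.
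\]
The pairs in the product form a matching. A given matching with $k\le a$ pairs occurs with probability at most $1/((a+B)\cdots(a+B-k+1))\le(B+1)^{-k}$. Each matching corresponds to a different term in the expansion of the claimed bound.
\end{proof}

For a cluster of narrow uniform distributions, this bound produces the function $\Gamma$.

\begin{lemma}\label{lem:cluster}
Let $0<\rho\le R/8$, $K\ge1$ and $u_1,\ldots,u_a\in(0,R]$. Suppose that
\begin{equation}\label{eq:good}
\#\{i:u_i\le w\}\le Km(w)\ \text{ for all }w,\qquad B+1\ge N(R)/K .
\end{equation}
For $|\theta|\le\rho$, let $\Lambda_\theta$ be as in Lemma \ref{lem:hide}, with $A=A_0:=[-R-\rho,R+\rho]$ and $g_i$ uniform on $[\theta-u_i,\theta+u_i]$. Write $\Delta=|\theta-\theta'|$. Then
\[
\E_Q\Lambda_\theta\Lambda_{\theta'}\le\exp\big(9K^3\,\Gamma(\Delta\vee\min_iu_i,R)\big),
\]
and $\E_Q\Lambda_\theta\Lambda_{\theta'}\le1$ if $\Delta\ge2\max_iu_i$.
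\end{lemma}

\begin{proof}
Let $r=\Delta\vee\min_iu_i\le R$. We have
\[
\int g_ig_l'\le\frac{\IND_{\Delta<u_i+u_l}}{2(u_i\vee u_l)}\le\frac1{u_i\vee u_l\vee r},
\]
and the first inequality gives the last claim. By \eqref{eq:good}, $\sum_i\varphi(u_i)\le K\int_{(0,R]}\varphi\,dm$ for every non-increasing $\varphi\ge0$. In particular, for $v\le R$,
\[
\sum_l\frac1{u_l\vee v}\le K\Big(F(v)-F(R)+\frac{m(R)}R\Big).
\]
Put $v=u_i\vee r$. Since $|A_0|\le3R$, the logarithm of the $i$-th factor in Lemma \ref{lem:hide} is at most
\[
\log\Big(1+3K^2\Big[\frac{F(v)}{F(R)}-1+\frac{m(R)}{N(R)}\Big]\Big)\le3K^2\Big[\log\frac{F(v)}{F(R)}+\frac{m(R)}{N(R)}\Big].
\]
The right side is non-increasing in $u_i$. By \eqref{eq:basic} and Fubini's theorem, its sum over $i$ is at most
\[
3K^3\Big[\int_{(0,R]}dm(u)\int_{u\vee r}^R\frac{m(w)}{N(w)}\frac{dw}w+h(R)\Big]
=3K^3\Big[\int_r^Rh(w)\frac{dw}w+h(R)\Big],
\]
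which is at most $9K^3\Gamma(r,R)$.
\end{proof}

Write $f^{[r]}(x)=f(|x|\vee r)$, and define $f_i^{[r]}$ in the same way. The function $f_i^{[r]}$ is the part of $f_i$ that comes from the event $W_i>r$.

\begin{proof}[Proof of Theorem \ref{thm:lower}(i)]
Let $\kappa\in(0,1/64)$, to be chosen at the end. By Lemma \ref{lem:crit}(a), $s^*(\kappa,1)$ is finite. Choose a scale $R\ge s^*(\kappa,1)/2$ that is not admissible. Since $h(w)<\kappa$ wherever $m(w)<\kappa$, we have
\begin{equation}\label{eq:nonadm}
\Gamma(r,R)\le2\kappa\log(eR/r)\qquad\text{for all }r\le R .
\end{equation}
Put $w_j=2^jR$. By \eqref{eq:basic}, $\sum_{j\ge0}4^{-j}h(w_j)\le C\kappa$. Let $J\ge0$ be the first index with $m(w_{J+2})>N(w_{J+2})/2$. It exists because $m(w)\to n$. Let $\rho=\epsilon R$, where $\epsilon\le1/8$. We consider the values $\mu=\theta\in[-\rho,\rho]$.

\emph{Step 1: a decomposition.} For $1\le j\le J$ let
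\[
\ell_{ij}=f_i^{[w_{j-1}]}-f_i^{[w_j]},\qquad g_{ij}^\theta(x)=\ell_{ij}(x-\theta)-\ell_{ij}(|x|+\rho).
\]
The function $g_{ij}^\theta$ vanishes outside $A_j=\{x:w_{j-1}-\rho\le|x|\le w_j+\rho\}$, and its integral $p_{ij}$ does not depend on $\theta$. By Assumption B,
\begin{equation}\label{eq:gsup}
0\le g_{ij}^\theta\le8\beta\rho\,m_i(w_j)/w_j^2 .
\end{equation}
With $A_0$ as in Lemma \ref{lem:cluster}, define $q_i^\theta$ by
\begin{equation}\label{eq:decomp}
f_i(x-\theta)=(f_i-f_i^{[R]})(x-\theta)+\sum_{j=1}^Jg_{ij}^\theta(x)+\sum_{j=0}^J\frac{f_i(w_{j+1})}4\IND_{A_j}(x)+q_i^\theta(x).
\end{equation}
The last two terms add up to
\[
\sum_{j=1}^J\ell_{ij}(|x|+\rho)+f_i^{[w_J]}(x-\theta)\ \ge\ f_i^{[R]}(|x|+\rho).
\]
Each $x$ belongs to at most two of the sets $A_j$, and $(|x|+\rho)\vee R\le w_{j+1}$ on $A_j$. So the third term of \eqref{eq:decomp} is at most half of this total. It follows that
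\begin{equation}\label{eq:q}
q_i^\theta(x)\ge\tfrac12f_i^{[w_J]}(x-\theta),\qquad q_i^\theta(x)-q_i^0(x)=f_i^{[w_J]}(x-\theta)-f_i^{[w_J]}(x).
\end{equation}

Thus \eqref{eq:decomp} is a mixture whose weights do not depend on $\theta$. Generate each $X_i$ by first choosing its component. In the order of \eqref{eq:decomp}, we call the components signal $0$, signal $j$, background $j$, and remainder. A point of signal $0$ is uniform on $[\theta-W_i,\theta+W_i]$, with $W_i$ conditioned to be at most $R$. Let $\mathcal T$ record the component of each index, and the values $W_i$ for signal $0$. Its law does not depend on $\theta$.

We give the statistician $\mathcal T$, the remainder points with their indices, and for each $0\le j\le J$ a \emph{block} consisting of the signal $j$ and background $j$ points in random order. A randomly permuted sample can be generated from these data. Given $\mathcal T$, the blocks and the remainder points are independent.

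Let $B_j$ be the number of background $j$ points. Since $|A_j|\ge w_j$ and $2wf(w)=N(w)-m(w)$,
\begin{equation}\label{eq:EB}
\E B_j=\tfrac14|A_j|f(w_{j+1})\ge N(w_j)/32\qquad\text{if }m(w_{j+1})\le N(w_{j+1})/2 .
\end{equation}
This covers all $1\le j\le J$.

\emph{Step 2: the remainder and the blocks $j\ge1$.} Averaged over $\mathcal T$, the squared Hellinger distance between the laws of the remainder points under $\theta$ and under $0$ is at most $\sum_iH^2(q_i^\theta,q_i^0)$. By \eqref{eq:q}, the inequality $\|g(\cdot-\theta)-g\|_2\le|\theta|\,\|g'\|_2$ and Assumption B, this is at most
\[
2\sum_iH^2\big(f_i^{[w_J]}(\cdot-\theta),f_i^{[w_J]}\big)\le\beta\rho^2\int_{w_J}^\infty\frac{m(x)}{x^3}dx\le\beta\rho^2\frac{N(w_J)}{w_J^2}\le C\epsilon^2\kappa .
\]
Here we used $m(x)\le xF(w_J)$ for $x\ge w_J$, and $N(w_J)\le4h(w_{J+2})$.

For $1\le j\le J$, Lemma \ref{lem:hide} and $H^2\le\log(1+\chi^2)$ bound the conditional squared Hellinger distance between block $j$ and a uniform list by
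\[
\frac{|A_j|}{B_j+1}\sum_{i,l\text{ of signal }j}\int\frac{g_{ij}^\theta g_{lj}^\theta}{p_{ij}p_{lj}}.
\]
Deleting two indices lowers $B_j$ by at most two. So, by Lemma \ref{lem:count}(c), the mean of $1/(B_j+1)$ given that $i$ and $l$ are of signal $j$ is at most $3/\E B_j$. By \eqref{eq:gsup}, \eqref{eq:EB} and $|A_j|\le2w_j$, the last display has expectation at most
\[
\frac{3|A_j|}{\E B_j}\Big[\int\Big(\sum_ig_{ij}^\theta\Big)^2+\sum_i\sup g_{ij}^\theta\Big]\le C\big(\epsilon^24^{-j}h(w_j)+\epsilon2^{-j}\big).
\]
All these bounds add up to at most $C\epsilon$. We may therefore replace the blocks $j\ge1$ by uniform lists, and the remainder by its law under $0$, at a cost of $C\sqrt\epsilon$ in total variation. Fix $\epsilon$ so that this cost is at most $1/20$. Now only block $0$ depends on $\theta$.

\emph{Step 3: block $0$.} If $m(2R)>N(2R)/2$, then $m(R)\le2h(2R)\le C\kappa$, so with probability at least $1-C\kappa$ there is no point of signal $0$. Otherwise, \eqref{eq:EB}, Lemma \ref{lem:count}(b),(c) and Markov's inequality show that the revealed $W_i$ and $B_0$ satisfy \eqref{eq:good} with probability at least $1-C/K$.

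Let $\theta,\theta'$ be independent and uniform on $[\rho/2,\rho]$. When \eqref{eq:good} holds, Lemma \ref{lem:cluster} and \eqref{eq:nonadm} bound the $\chi^2$ divergence of the mixture over $\theta$ from a uniform list by
\begin{equation}\label{eq:chi}
\E\Big(\frac{eR}{|\theta-\theta'|}\Big)^{18K^3\kappa}-1 .
\end{equation}
This quantity depends only on $\epsilon$ and $K^3\kappa$, and tends to zero with $\kappa$. The same bound holds for the interval $[-\rho,-\rho/2]$. Choose $K$ large and then $\kappa$ small. The two mixtures of the laws of the data are then within $1/10$ of a common law in total variation, and hence within $1/5$ of each other.

On average over $\theta$ and $\pi$, the sign of $\wt\mu$ therefore differs from that of $\theta$ with probability at least $2/5$. In that case the error is at least $\rho/2\ge\epsilon s^*(\kappa,1)/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}(ii)]
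We remove the information at large widths by a change of measure, and then argue as in Step 3. Let $\kappa$ be small, so that $s^*(\kappa,L)$ is finite. Choose a scale $R\ge s^*(\kappa,L)/2$ that is not admissible, and let $\rho=R/8$. Under Assumption B the function $m$ is continuous, so we may choose $r_0$ with $m(r_0)=\kappa L$. Then
\begin{equation}\label{eq:nonadm2}
\Gamma(r,R)\le\kappa\big(L+\log_+(R/r)\big)\qquad\text{for all }r\ge r_0 .
\end{equation}
Let $r_1=r_0\vee Re^{-L}$. Put $\ell=f^{[r_0]}-f^{[r_1]}$ if $m(2R)\le N(2R)/2$, and $\ell=0$ otherwise. The non-negative function $f-\ell-f^{[r_1]}$ has integral at most $24\kappa L$. Indeed, the integral is $\kappa L$ unless $m(2R)>N(2R)/2$ and $r_1>r_0$, and then it is $m(r_1)\le2h(2R)\le24\Gamma(2R,R)$.

For $|\theta|\le\rho$ define
\[
\wt f_\theta(x)=\ell(x-\theta)+f^{[r_1]}(|x|+\rho)\le f(x-\theta).
\]
Its integral $\wt n$ does not depend on $\theta$. By Lemma \ref{lem:crit}(a), $\wt n\ge n-24\kappa L-N(R)\ge n/2$ for small $\kappa$. Note that $f^{[r_1]}(|x|+\rho)=\min_\pm f^{[r_1]}(x\pm\rho)$, and that $H^2(a+b,a'+b')\le H^2(a,a')+H^2(b,b')$. Lemma \ref{lem:hell} in the Appendix then gives
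\[
H^2\big(\wt f_\theta,f(\cdot-\theta)\big)\le24\kappa L+C\Gamma(r_1,R)\le C\kappa L .
\]
The densities $\wt p_\theta=\wt f_\theta/\wt n$ and $p_\theta=f(\cdot-\theta)/n$ thus satisfy $H^2(\wt p_\theta,p_\theta)\le C\kappa L/n$, since normalizing at most doubles the Hellinger distance. As $\wt p_\theta\le2p_\theta$, we have $\mathrm{KL}\le\chi^2\le6H^2$ for this pair. Therefore $\mathrm{KL}(\wt p_\theta^{\otimes n}\|p_\theta^{\otimes n})\le C\kappa L$.

We claim that, for some $\theta$, the event $|\wt\mu-\theta|\ge\rho/2$ has probability at least $2/5$ under $\wt p_\theta^{\otimes n}$. This is clear if $\ell=0$. Otherwise $r_1=Re^{-L}$ and $m(2R)\le N(2R)/2$. Split $\wt f_\theta$ into the signal $\ell(x-\theta)$, the background $f(2R)\IND_{A_0}$, and a non-negative remainder that does not depend on $\theta$. The expected number of background points is at least $N(R)/4$. The signal points have $W_i\in(r_0,r_1]$, and the expected number with $W_i\le w$ is at most $2m(w)$. So \eqref{eq:good} holds with probability at least $1-C/K$. In that case $\E_Q\Lambda_\theta\Lambda_{\theta'}\le1$ if $\Delta\ge2r_1$. If $\Delta<2r_1$, then $L\le\log(2R/\Delta)$, and Lemma \ref{lem:cluster} and \eqref{eq:nonadm2} give $\E_Q\Lambda_\theta\Lambda_{\theta'}\le(eR/\Delta)^{18K^3\kappa}$. Hence the bound \eqref{eq:chi} holds again, and the claim follows as in Step 3.

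Let $p$ be the probability of the same event under $p_\theta^{\otimes n}$. By the data processing inequality, $\frac25\log(1/p)\le C\kappa L+\log2$. Since $L\ge2>\frac52\log2$, we get $p>e^{-L}$ for small $\kappa$.
\end{proof}

\section{Examples and comparison with earlier bounds}\label{sec:ex}

\subsection{Examples}

In this subsection the observations are normal and $L=1$.

\begin{example}(Many widths contribute.)
Let $\sigma_i=i^{2/3}$. By \eqref{eq:gauss}, $h(w)$ is of order $n^{-1/3}w^5$ for $w\le1$, of order $n^{-1/3}w^2$ for $1\le w\le n^{2/3}$, and of order $n$ beyond. Hence $\Gamma(r,s)\asymp s^2n^{-1/3}\log n$ for $r\le s\le n^{1/3}$. For large $n$, all scales above $n^{1/3}$ are admissible by Lemma \ref{lem:crit}(a). The optimal error is therefore of order $n^{1/6}/\sqrt{\log n}$. Each of about $\log n$ dyadic widths supplies an equal share of the information.
\end{example}

\begin{example}(The subset-of-signals model.)
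Let $\mathcal R(n,k)$ be the infimum of those $t$ for which some estimator has error at most $t$ with probability at least $1-1/e$, for every $\mu$ and every sequence with $\#\{i:\sigma_i\le1\}\ge k$. Here the difference between $\kappa_0$ and $\kappa_1$ costs only a constant factor in the error.
\end{example}

\begin{corollary}\label{cor:sos}
Let $C\log n\le k\le n$ and $q=\sqrt n/k^2$. Then
\[
\mathcal R(n,k)\asymp\begin{cases}q\log(eq)&\text{if }k\le n^{1/4},\\ q^{1/3}&\text{if }k\ge n^{1/4},\end{cases}
\]
and $\wh\mu$ attains this rate without knowing $k$.
\end{corollary}

\begin{proof}
Denote the right side by $\varrho$. For the upper bound, let $s$ be a scale that is not admissible for $\kappa_1$. We have $N(1)\ge m(1)\ge ck$. Parts (a) and (c) of Lemma \ref{lem:crit} give $N(s)\lesssim\sqrt n$ and $F(s)>F(1)/4$. Thus $N(1)\lesssim\sqrt n/s$ and $h(1)\gtrsim s/q$. Since $r=1$ is not a witness, \eqref{eq:basic} yields
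\[
\frac{s\wedge s^3}{q}\lesssim(1\wedge s^2)\Gamma(1,1)\le\Gamma(1,s)\le\kappa_1(1+\log_+s).
\]
This implies $s\lesssim\varrho$, and Theorem \ref{thm:upper} applies.

For the lower bound, let $s=\eta\varrho$ and $\tau=1\vee C_2s\sqrt n$. Take $k$ standard deviations equal to $1$ and the others equal to $\tau$. By \eqref{eq:gauss},
\[
h(w)\lesssim\frac{k^2\tau}{n}\Big(w^5\wedge\frac1w\Big)+n\Big(1\wedge\frac w\tau\Big)^5,
\qquad
\Gamma(r,s)\lesssim\frac{k^2\tau}{n}\cdot\frac{1\wedge s^2}{1\vee r}+\frac{ns^2}{\tau^2}.
\]
The last term is at most $C_2^{-2}$, and so is the preceding one if $\tau=1$. Fix $C_2$ so that these cases contribute less than $\kappa_0/2$ to $\Gamma(r,s)$. If $\tau>1$, the first term equals $C_2(s\wedge s^3)/(q(1\vee r))$. For $q\le1$ this is at most $C_2\eta^3$. For $q\ge1$ we have $q\le s/\eta$, so it is at most
\[
C_2\eta\,\frac{\log(eq)}{1\vee r}\le C_2\eta\Big(2+\log\frac1\eta+\log_+\frac sr\Big).
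\]
For a small constant $\eta$ the scale $s$ is thus not admissible for $\kappa_0$, and Theorem \ref{thm:lower}(i) applies.
\end{proof}

\subsection{Earlier general bounds}

\subsubsection*{The bound of Devroye, Lattanzi, Lugosi and Zhivotovskiy}

\begin{corollary}\label{cor:dllz}
Let Assumption A hold, let $\sigma_i^2\in(0,\infty]$ be the variance of $X_i$, and let $n\ge CL$. With probability at least $1-\delta$, we have $|\wh\mu-\mu|\le Ct$ for every $t$ such that
\[
\#\{i:\sigma_i\le t\}\ge C\sqrt{N(t)\log(n/\delta)}\qquad\text{or}\qquad N(t)\ge\sqrt{nL}.
\]
\end{corollary}

\begin{proof}
Since $\E W_i^2=3\sigma_i^2$, we have $m(3t)\ge\frac23\#\{i:\sigma_i\le t\}$. Also $N(3t)\le3N(t)$. Under the first condition, $h(3t)$ is thus at least a large multiple of $\log(n/\delta)$. By \eqref{eq:basic} and Lemma \ref{lem:crit}(b) with $r=3t$, every $s\ge3t$ is admissible. Under the second condition, let $s\ge4\sqrt{32\kappa_1}\,t$. If $F(s)>F(t)/4$, then Lemma \ref{lem:crit}(a) applies. Otherwise Lemma \ref{lem:crit}(c) does, because $n\ge CL$.
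\end{proof}

The main theorem of \citet{DLLZ} bounds the error by the minimum of two terms. Their condition on the length of the modal interval, with its constant taken large, implies our first condition. Their second term is $t\log(n/\delta)$, where the $\sigma_i$ are sorted increasingly and
\[
t=\frac1b\max_{1\le j\le k}\frac{k+1-j}{\sum_{i\ge j}\sigma_i^{-1}},\qquad k=8\sqrt{2n\log(6/\delta)}.
\]
They take $k$ to be an integer and assume $\PP\{|X_i-\mu|\ge u\sigma_i\}\le e^{-bu}$. This assumption gives $N(t)\ge\frac12\sum_i(1\wedge bt/\sigma_i)\ge k/2$, as one sees by considering $j=1+\#\{i:\sigma_i\le bt\}$. So $t$ satisfies our second condition. For $n\ge CL$, Theorem \ref{thm:upper} therefore implies their bound, without the factor $\log(n/\delta)$ in the second term.

\subsubsection*{The Hellinger modulus}

Let $\bar f=f/n$ and $\omega(\eta)=\sup\{s\ge0:H^2(\bar f,\bar f(\cdot-s))\le\eta\}$.

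\begin{corollary}\label{cor:hell}
Under Assumptions A and B, with probability at least $1-\delta$,
\[
|\wh\mu-\mu|\le8\,\omega\Big(\frac{C\log(n/\delta)}{n}\Big).
\]
Moreover, Theorem \ref{thm:lower}(i) holds with $c\,\omega(c/n)$ in place of $c_0s^*(\kappa_0,1)$.
\end{corollary}

\begin{proof}
Suppose that $H^2(f,f(\cdot-s))>C\log(n/\delta)$. The left side is at most $2n$, so for $C$ large we may choose $r$ with $m(r)=4\kappa_1L$. The function $f-f^{[r]}$ has integral $m(r)$. By Lemma \ref{lem:hell}, $H^2(f,f(\cdot-s))\le2m(r)+C'\Gamma(r,s)$. So $s$ is admissible by Lemma \ref{lem:crit}(b), which proves the first claim.

For the second, let $K=\lceil\kappa_1/\kappa_0\rceil$, and apply Theorem \ref{thm:upper} to $Kn$ independent observations with density $\bar f(\cdot-\mu)$. By Remark \ref{rem:rep}, the error is at most $8s^*(\kappa_0,1)$ with probability at least $1-1/e$. If $s>16s^*(\kappa_0,1)$, the laws of this sample for $\mu=0$ and $\mu=s$ are thus at total variation distance greater than $1/4$. Hence $KnH^2(\bar f,\bar f(\cdot-s))>1/16$, that is, $\omega(1/(16Kn))\le16s^*(\kappa_0,1)$.
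\end{proof}

\begin{remark}
The term $\log n$ in Corollary \ref{cor:hell} is necessary. Take the sequence from the lower bound of Corollary \ref{cor:sos}, with $k=\lceil n^{1/8}\rceil$. Then $N(1)\lesssim k^2/\log n$. Shifting $f$ by $s\ge1$ lowers its integral over $[-1,1]$ by at least $ck$, so $H^2(f,f(\cdot-s))\gtrsim k^2/N(1)\gtrsim\log n$. Thus $\omega(c\log(n)/n)\le1$, while no estimator can guarantee an error of order smaller than $n^{1/4}\log n$.
\end{remark}

\section{Concluding remarks}

Theorems \ref{thm:upper} and \ref{thm:lower} use different values of $\kappa$, and $s^*$ can jump as $\kappa$ varies. For a general sequence of variances the bounds therefore match in the sense of Remark \ref{rem:rep}, after a constant change of the sample size. We do not know whether some adaptive estimator matches the oracle without this change. The difference matters when very few observations are precise, and it is the reason for the restriction $k\ge C\log n$ in Corollary \ref{cor:sos}.

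Part (ii) of Theorem \ref{thm:lower} does not extend to all fixed sequences. If two standard deviations tend to zero and the others equal one, the closest pair of observations locates $\mu$ with any prescribed accuracy and confidence. For large $L$, the condition $m(r)\ge\kappa L$ disregards such a pair. The optimal dependence on $\delta$ for every fixed sequence remains open. We have also made no attempt to optimize the constants or the running time.

\appendix
\section{Auxiliary inequalities}

\begin{lemma}\label{lem:count}
Let $V_1,\ldots,V_n$ be independent with values in $(0,\infty]$. For $w<\infty$, let $Z(w)=\#\{i:V_i\le w\}$ and $M(w)=\E Z(w)$.
\begin{itemize}
\item[(a)] With probability at least $1-Ce^{-cM(r)}$, we have $M(w)/4\le Z(w)\le4M(w)$ for all $w\ge r$.
\item[(b)] For $K\ge4$, with probability at least $1-17/K$, we have $Z(w)\le KM(w)$ for all $w$.
\item[(c)] If $B$ is a sum of independent indicators, then $\E[1/(B+1)]\le1/\E B$.
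\end{itemize}
\end{lemma}

\begin{proof}
On an interval where $a\le M(w)<2a$, the infimum and the supremum of $Z$ are sums of independent indicators with means in $[a,2a]$. By Chernoff's bound, both lie in $[a/2,4a]$ except with probability $2e^{-a/8}$. Summing over $a=2^kM(r)$, $k\ge0$, gives (a), which is trivial if $M(r)<1$.

For (b), take $a=2^k/K$. By Chebyshev's inequality, the supremum exceeds $Ka$ with probability at most $8/(2^kK)$. On the set where $M<1/K$, the function $Z$ vanishes except with probability $1/K$. Summing gives (b).

Finally, $\E[1/(B+1)]=\int_0^1\E t^B\,dt\le\int_0^1e^{-(1-t)\E B}dt\le1/\E B$.
\end{proof}

\begin{lemma}\label{lem:hell}
Under Assumptions A and B, $H^2(f^{[r]},f^{[r]}(\cdot-s))\le C\Gamma(r,s)$ for all $r,s>0$.
\end{lemma}

\begin{proof}
First, $f'(x)^2/f(x)\le Ch(x)/x^3$ for almost all $x>0$. Indeed, if $m(x)\ge N(x)/2$, the Cauchy--Schwarz inequality gives $f'^2/f\le\sum_if_i'^2/f_i\le\beta m/x^3\le2\beta h/x^3$. Otherwise $f(x)\ge N(x)/(4x)$, and we use $|f'|\le\beta m/x^2$.

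Let $g=\sqrt{f^{[r]}}$, which is locally Lipschitz by Assumption B. By the Cauchy--Schwarz inequality,
\[
\int_{|x|\ge2s}\big(g(x)-g(x-s)\big)^2dx\le s^2\int_{|x|\ge s}g'(x)^2dx .
\]
For $|x|<2s$, both $g(x)$ and $g(x-s)$ are at least $g(3s)$. By Hardy's inequality,
\[
\int_{|x|<2s}\big(g(x)-g(x-s)\big)^2dx\le4\int_0^{3s}\big(g(x)-g(3s)\big)^2dx\le16\int_0^{3s}x^2g'(x)^2dx .
\]
The sum of the two bounds is at most $C\int_r^\infty(x\wedge s)^2f'(x)^2/f(x)\,dx\le C\Gamma(r,s)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Chierichetti et~al.(2014)]{CDKL}
F.~Chierichetti, A.~Dasgupta, R.~Kumar, and S.~Lattanzi. Learning entangled single-sample Gaussians. In \emph{SODA}, 2014.

\bibitem[Compton and Schramm(2026)]{CS}
S.~Compton and T.~Schramm. Algorithms for adaptive and heteroskedastic linear regression at the computational threshold. arXiv:2608.18402, 2026.

\bibitem[Compton and Valiant(2024)]{CV24}
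S.~Compton and G.~Valiant. Near-optimal mean estimation with unknown, heteroskedastic variances. In \emph{STOC}, 2024. arXiv:2312.02417.

\bibitem[Compton and Valiant(2025)]{CV25}
S.~Compton and G.~Valiant. Attainability of two-point testing rates for finite-sample location estimation. arXiv:2502.05730, 2025.

\bibitem[Devroye et~al.(2023)Devroye, Lattanzi, Lugosi, and Zhivotovskiy]{DLLZ}
L.~Devroye, S.~Lattanzi, G.~Lugosi, and N.~Zhivotovskiy. On mean estimation for heteroscedastic random variables. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 59(1):1--20, 2023. arXiv:2010.11537.

\bibitem[Diakonikolas et~al.(2025)]{DKLP}
I.~Diakonikolas, D.~M. Kane, S.~Liu, and T.~Pittas. Entangled mean estimation in high-dimensions. arXiv:2501.05425, 2025.

\bibitem[D\"umbgen and Spokoiny(2001)]{DS}
L.~D\"umbgen and V.~Spokoiny. Multiscale testing of qualitative hypotheses. \emph{Ann. Statist.}, 29:124--152, 2001.

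\bibitem[D\"umbgen and Walther(2008)]{DW}
L.~D\"umbgen and G.~Walther. Multiscale inference about a density. \emph{Ann. Statist.}, 36:1758--1785, 2008.

\bibitem[Feller(1971)]{Feller}
W.~Feller. \emph{An Introduction to Probability Theory and Its Applications}, volume~II. Wiley, second edition, 1971.

\bibitem[Han et~al.(2026)Han, Shetty, and Shkrob]{HSS}
Y.~Han, A.~Shetty, and J.~Shkrob. An empirical Bayes perspective on heteroskedastic mean estimation. arXiv:2603.13499, 2026.

\bibitem[Ingster and Suslina(2003)]{IS}
Yu.~I. Ingster and I.~A. Suslina. \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, 2003.

\bibitem[Liang and Yuan(2020)]{LY}
Y.~Liang and H.~Yuan. Learning entangled single-sample Gaussians in the subset-of-signals model. In \emph{COLT}, 2020. arXiv:2007.05557.

\bibitem[Pensia et~al.(2022)]{PJL}
A.~Pensia, V.~Jog, and P.-L. Loh. Estimating location parameters in sample-heterogeneous distributions. \emph{Information and Inference}, 11, 2022.

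\bibitem[Stone(1975)]{Stone}
C.~J. Stone. Adaptive maximum likelihood estimators of a location parameter. \emph{Ann. Statist.}, 3:267--284, 1975.

\bibitem[Wang and Gao(2026)]{WG}
Q.~Wang and C.~Gao. Instance-optimal adaptive location estimation via multiscale mid-summaries. arXiv:2609.20749, 2026.

\end{thebibliography}

\end{document}
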